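\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\bw}{\bm w}
\newcommand{\far}{\mathrm{far}}

\begin{document}

\title[Expansions of Wishart Ensembles with Arbitrary Covariance]{Asymptotic Expansions of the Limit Laws of Wishart Ensembles with Arbitrary Covariance at the Soft Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Gaussian and the null Wishart ensembles, Bornemann expanded the distribution of the largest eigenvalue into linear forms in the derivatives of the Tracy--Widom law, with a proof for $\beta=2$ and ten terms. We prove such an expansion for Wishart ensembles with an arbitrary covariance matrix, for every $\beta>0$, to every order, and with any fixed number of spikes in the critical window of the Baik--Ben Arous--P\'ech\'e transition. The bulk of the covariance enters only through a sequence of power sums, which play the part of the cumulants in an Edgeworth expansion. Their coefficients are universal polynomial differential operators applied to the limit law. The error is bounded by an analogue of the Lyapunov ratio, uniformly in the dimension, the degrees of freedom and the bulk of the covariance. Gaussian ensembles with an arbitrary external source are covered as a limit.
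\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and notation}
Let $Y$ be an $n\times p$ matrix of independent real, complex or quaternionic standard Gaussians ($\beta=1,2,4$), normalized by $\E|Y_{ij}|^2=1$. Let $\Sigma$ be a covariance matrix with eigenvalues $\ell_1\ge\dots\ge\ell_n>0$. Then $\Sigma^{1/2}YY^*\Sigma^{1/2}$ is a Wishart matrix with $p$ degrees of freedom. We write throughout
\[
\alpha=2/\beta,\qquad Q=1-\alpha,\qquad \hat p=p+Q,
\]
and we put $(d,d')=(n,p)$ if $p>n-1$ and $(d,d')=(p,n)$ otherwise. The $d$ nonzero eigenvalues have the joint density
\begin{equation}\label{eq:pdf}
Z^{-1}(\det\Sigma)^{-p/\alpha}\,{}_0F_0(-\lambda/\alpha,\Sigma^{-1})\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_{i=1}^d\lambda_i^{(d'-d+1)/\alpha-1}.
\end{equation}
Here $\lambda$ is padded with zeros, and ${}_0F_0(\lambda,y)=\sum_\pi C_\pi(\lambda)C_\pi(y)/(|\pi|!\,C_\pi(1^n))$ in terms of the Jack polynomials $C_\pi$ of parameter $\alpha$. Formula \eqref{eq:pdf} defines the Wishart ensemble for every $\beta>0$, where $p$ is a positive integer or a real number larger than $n-1$; cf.\ \cite{DEKV,SH}. We assume $\hat p\ge1$, which for real matrices means at least two observations, and study
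\[
E_\beta(\Sigma,p;x)=\prob(\lambda_{\max}\le x).
\]
The null case $\Sigma=I$ is the Laguerre ensemble. The Tracy--Widom distributions $F_\beta$ \cite{TW} are normalized as in \cite{RRV}, where they are constructed for all $\beta>0$.

\subsection{Prior work}
In the null case and for the Gaussian ensembles, the rate $O(n^{-2/3})$ for $\beta=1,2$ is due to El Karoui \cite{EK06}, Johnstone and Ma \cite{JM} and Ma \cite{Ma}. The first correction for $\beta=2$ was studied by Choup \cite{Ch} and by Forrester and Trinh \cite{FT}. Our starting point is the work of Bornemann \cite{B1}, who found expansions
\begin{equation}\label{eq:B}
F_\beta(t)+\sum_{j=1}^m h^j\sum_{k=1}^{2j}p_{\beta,jk}(t,\tau)F_\beta^{(k)}(t)+O(h^{m+1}),\qquad h\asymp(n\wedge p)^{-2/3},
\end{equation}
with polynomials $p_{\beta,jk}$ and a parameter $\tau$ that encodes $p/n$. His Theorems 2.1 and 3.1 prove \eqref{eq:B} for $\beta=2$ and $m\le10$, with $p/n$ bounded above and below in the Laguerre case. For $\beta=1,4$ he derived it from two hypotheses. Generating functions are treated under the same restrictions in \cite{B3}, and level densities in \cite{FRS}. Liu, Mao and Zhang \cite{LMZ} proved that expansions exist to all orders for unitary ensembles of Gaussian and Laguerre type. In the recent account \cite{AB}, the linear form of the terms is still verified one order at a time.

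Much less is known for $\Sigma\ne I$. The Tracy--Widom limit was proved by El Karoui \cite{EK07} for $\beta=2$ and by Lee and Schnelli \cite{LS} for $\beta=1$, and Wang \cite{Wa} obtained a polynomial rate. The limit laws with critical spikes were found by Baik, Ben Arous and P\'ech\'e \cite{BBP} for $\beta=2$. Bloemendal and Vir\'ag found them for one spike and all $\beta$ \cite{BV1}, and for several spikes and $\beta=1,2,4$ \cite{BV2}. A first Edgeworth correction is known for a supercritical spike, where the limit is Gaussian \cite{YJ}. We know of no published expansion at the soft edge for a general $\Sigma$.

\subsection{The new findings}
Fix the number $r\ge0$ of eigenvalues of $\Sigma$ that are set aside as spikes, and let $n>r$. Define $c_*\in(0,1/\ell_{r+1})$, $\mu$ and $\sigma$ by
\[
\sum_{j>r}\frac1{(\ell_j^{-1}-c_*)^2}=\frac{\hat p}{c_*^2},\qquad
\mu=\frac{\hat p}{c_*}+\sum_{j>r}\frac1{\ell_j^{-1}-c_*},\qquad
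\sigma^3=\frac{\hat p}{c_*^3}+\sum_{j>r}\frac1{(\ell_j^{-1}-c_*)^3}.
\]
These are the constants of \cite{EK07}, with $\hat p$ in place of $p$. We encode the ensemble by points $z_j$ with charges $q_j$:
\begin{equation}\label{eq:z}
z_0=-\sigma c_*,\quad q_0=-\hat p,\qquad z_j=\sigma(\ell_j^{-1}-c_*),\quad q_j=1\quad(1\le j\le n).
\end{equation}
The points $\bw=(w_1,\dots,w_r)=(z_1,\dots,z_r)$ are called \emph{near}. The others, including $z_0$, are called \emph{far}. For $k\ge2$ put
\begin{equation}\label{eq:kappa}
\kappa_k=\sum_\far q_jz_j^{-k},\qquad \bar\kappa_k=\sum_\far|q_j|\,|z_j|^{-k},\qquad \eps=\max_\far|z_j|^{-1}.
\end{equation}
Then $\kappa_2=0$, $\kappa_3=\bar\kappa_3=1$, and $\eps^k\le\bar\kappa_k\le\eps^{k-3}\le1$ for $k\ge3$. Under the customary assumptions ($p\asymp n$, $\ell_j\asymp1$, and $c_*\ell_{r+1}$ bounded away from $1$) we have $\eps\asymp n^{-1/3}$. For $\Sigma=I$ we have $\eps\asymp(n\wedge p)^{-1/3}$.

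Give $\kappa_k$ the weight $k-3$, and let $|\nu|$ be the weight of a monomial $\kappa^\nu$ in $\kappa_4,\kappa_5,\dots$ Our main result, Theorem~\ref{thm:main}, is the expansion
\[
E_\beta(\Sigma,p;\mu+\sigma t)=\sum_{|\nu|\le m}\kappa^\nu D_\nu F_\beta(t;\bw)+O(\bar\kappa_{m+4}).
\]
It holds for all $\beta$, $r$ and $m$, for bounded $\bw$, and uniformly in $t\in\R$, $n$, $p$ and $\Sigma$. The $D_\nu$ are differential operators with polynomial coefficients, given by a finite recursion. For example, if $r=0$,
\begin{equation}\label{eq:first}
E_\beta\big(\Sigma,p;\mu+\sigma(t+\tfrac12Q\kappa_4)\big)=F_\beta(t)+\Big(\frac{\kappa_4^2}4-\frac{\kappa_5}5\Big)t^2F_\beta'(t)+\frac2\beta\Big(\frac{\kappa_4^2}8-\frac{\kappa_5}5\Big)F_\beta''(t)+O(\bar\kappa_6).
\end{equation}
In Part II we pass to Gaussian ensembles with an external source. There we also deduce \eqref{eq:B}, without restrictions, as the special case $\Sigma=I$, $r=0$.

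We treat only the largest eigenvalue, and the theorem says nothing useful about spikes deep in the supercritical regime. For term-wise differentiation we need one mild extra condition.

\subsection{Proof strategy}
As a function of $\Sigma^{-1}$, the distribution $E_\beta$ satisfies Muirhead's differential equations, one for each eigenvalue of $\Sigma$. The equations of the far points become Virasoro constraints in the variables $\kappa_k$. These have exactly one formal solution with a given leading term, which produces the operators $D_\nu$. The equation of the point $z_1$ obeys a maximum principle, and this turns the formal solution into an asymptotic expansion.

Several ideas are borrowed. The equation of $z_1$ is a finite-$n$ relative of the equation of Bloemendal and Vir\'ag \cite{BV1}, whose link with conformal field theory is discussed by Rumanov \cite{Ru}. Its compatibility with the other equations is Dub\'edat's commutation relation for Loewner evolutions \cite{Du}. Virasoro constraints for gap probabilities are classical \cite{AvM}. The triangular argument that solves them is familiar from irregular vectors \cite{GT} and Airy structures \cite{KS}.

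Constants $C$ depend only on $\beta$, $r$ and the orders and exponents held fixed.

\part*{Part I. Arbitrary Covariance}

\section{Expansion at the soft edge of the Wishart ensembles}

\begin{theorem}\label{thm:main}
Fix $\beta>0$ and $r\ge0$. There are a smooth function $F_\beta(t;\bw)$ on $\R\times\R^r$ and differential operators $D_\nu$ in $t,\bw$, of order at most $|\nu|$ and with coefficients in $\Q[\alpha,t,\bw]$, such that the remainders in
\begin{equation}\label{eq:main}
E_\beta(\Sigma,p;\mu+\sigma t)=\sum_{|\nu|\le m}\kappa^\nu D_\nu F_\beta(t;\bw)+R_m(t)
\end{equation}
have the following properties for every $m\ge0$.

\smallskip
{\rm(I)} With $C=C(\beta,r,m)$, and for all $n$, $p$ and $\Sigma$,
\[
\sup_{t\in\R}|R_m(t)|\le C(1+|\bw|)^C\,\bar\kappa_{m+4}.
\]

{\rm(II)} Fix $t_0$, $K$ and $A$. As $\eps\to0$, uniformly for $t\ge t_0$ and bounded $\bw$,
\[
R_m(t)=\bar\kappa_{m+4}\cdot O(e^{-Kt}).
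\]
If $np\,\sigma^2/\mu^2\le\eps^{-A}$, each $t$-derivative of $R_m$ obeys the same bound.

\smallskip
{\rm(III)} The function $F_\beta$ is the Tracy--Widom law if $r=0$, and the law of \cite{BV1} if $r=1$. We have $D_0=1$, and the operator multiplying $\kappa_4$ is
\[
\tfrac14\Big(\sum_{a=1}^r(t+w_a^2)\partial_{w_a}-(r+2Q)\partial_t\Big).
\]
If $r=0$, the operators multiplying $\kappa_5$ and $\kappa_4^2$ are
\[
-\tfrac15(t^2\partial_t+\alpha\partial_t^2)\qquad\text{and}\qquad\tfrac14t^2\partial_t+\tfrac18(\alpha+Q^2)\partial_t^2 .
\]
\end{theorem}

The case $m=0$ identifies $F_\beta(t;\bw)$ as the limit law with $r$ critical spikes. For $\beta=1,2,4$ it is thus the law of \cite{BBP,BV2}, up to normalization. Since $\kappa_2=0$ and $\kappa_3=1$ give $\hat pz_0^{-2}\ge1/(2\eps)$, and $\mu/\sigma\ge\hat p/|z_0|$, we have $np\,\sigma^2/\mu^2\le Cn$. So the condition in (II) holds whenever $n$ grows at most polynomially in $1/\eps$. It also holds for $\Sigma=I$, whatever $p/n$ is.

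\begin{remark}
There is no gap between the subcritical and the critical regime. Let $\eps\to0$, with $w_1$ bounded below and no upper bound on $\bw$. If $1=\delta_0>\dots>\delta_{r+1}>0$, one of the intervals $(\eps^{-\delta_{i+1}},\eps^{-\delta_i}]$ contains no $w_a$. Counting the spikes above it as far replaces $\eps$ by $O(\eps^{\delta_i})$ and $|\bw|$ by $O(\eps^{-\delta_{i+1}})$. If the $\delta_i$ decrease fast enough, (I) then gives an error below any prescribed power of $\eps$.
\end{remark}

The proof occupies Sections~\ref{sec:pde}--\ref{sec:proof}.

\subsection{Differential equations}\label{sec:pde}
Let $G(y)=\prob(\lambda_{\max}\le1)$ for $\Sigma^{-1}=\operatorname{diag}(y)$, so that $E_\beta(\Sigma,p;x)=G(x/\ell_1,\dots,x/\ell_n)$. We use two standard formulas \cite[Chaps.~12--13]{Fo}, in which $(\cdot)_\pi$ is the generalized Pochhammer symbol. First, $C_\pi(1^d)/C_\pi(1^n)=(d/\alpha)_\pi/(n/\alpha)_\pi$. Second, by Kadell's integral, the mean of $C_\pi(\lambda)/C_\pi(1^d)$ over $[0,1]^d$, weighted by the two products in \eqref{eq:pdf}, is $(d'/\alpha)_\pi/((n+p-1)/\alpha+1)_\pi$. The Laguerre limit of this integral and the binomial theorem show that $Z$ does not depend on $\Sigma$. Term-wise integration then gives, as in \cite{DEKV,SH},
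\begin{equation}\label{eq:1F1}
G(y)=\text{const}\cdot\prod_jy_j^{p/\alpha}\cdot{}_1F_1\Big(\frac p\alpha;\frac{n+p-1}\alpha+1;-\frac y\alpha\Big).
\end{equation}
In particular, $G$ is smooth and symmetric on $(0,\infty)^n$.

\begin{lemma}\label{lem:apriori}
We have $1-G(y)\le p\sum_j1/y_j$, and $G(y)\to0$ as $y_1\to0$, uniformly in the other variables. If $np\ge1$, then $|\partial_x^kE_\beta(\Sigma,p;x)|\le C_k(\sqrt{np}/x)^k$.
\end{lemma}

\begin{proof}
The function ${}_0F_0$ is the Dunkl--Bessel function of type $A$ \cite{BF}. By R\"osler's theorem \cite{Ro}, it equals $\int e^{\langle\xi,y\rangle}m_\lambda(d\xi)$, with a probability measure $m_\lambda$ on the convex hull of the permutations of $\lambda$. Inserting this into \eqref{eq:pdf} gives a joint law of $(\lambda,\xi)$ in which $\max_j\xi_j\le\lambda_{\max}\le\sum_j\xi_j$. The law of $\lambda$ given $\xi$ does not depend on $y$. Since $Z$ does not depend on $y$ either, Laplace inversion shows that the $\xi_j$ are independent Gamma variables with shape $p/\alpha$ and mean $p/y_j$. The first two claims follow.

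Moreover, $G$ is the integral of a fixed function with values in $[0,1]$ against these Gamma densities. So $E_\beta$ is holomorphic for $\Re x>0$, with modulus at most $(|x|/\Re x)^{np/\alpha}$. Apply Cauchy's estimate on the disc of radius $x/(2\sqrt{np})$.
\end{proof}

By Muirhead \cite[\S7.5]{Mu} for $\beta=1$ and Kaneko \cite{Ka} in general, $f={}_1F_1(a;c;x)$ satisfies
\[
x_i\partial_i^2f+\Big(c-\frac{n-1}\alpha-x_i\Big)\partial_if+\frac1\alpha\sum_{j\ne i}\frac{x_i\partial_if-x_j\partial_jf}{x_i-x_j}=af\qquad(1\le i\le n).
\]
By \eqref{eq:1F1}, the functions $U_i=y_i\partial_iG$ therefore satisfy
\[
\Big(\alpha\partial_i+1-\frac p{y_i}\Big)U_i+\sum_{j\ne i}\frac{U_i-U_j}{y_i-y_j}=0.
\]
Now put $y_j=\gamma(z_j-z_0)$, with $\gamma>0$ fixed and $z_0,\dots,z_n$ free variables. With $\partial_j=\partial/\partial z_j$, the system becomes
\begin{equation}\label{eq:M}
M_iG=0,\qquad M_i=\alpha\partial_i^2+\gamma\partial_i+\sum_{0\le j\le n,\ j\ne i}\frac{q_j\partial_i-\partial_j}{z_i-z_j}\qquad(1\le i\le n).
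\end{equation}
We regard the $\kappa_k$ as functions of these variables, and we add
\[
\kappa_1=-t=\sum_\far q_j/z_j-\gamma .
\]
At the points \eqref{eq:z}, and for $\gamma=\mu/\sigma+t$, the value of $G$ is the left side of \eqref{eq:main}.

\subsection{Functional form of the expansion terms}\label{sec:alg}
Put $J_k=k\,\partial/\partial\kappa_k$ for $k\ge1$, $J_k=0$ for $k\le0$, and $J(z)=\sum_kz^{-k-1}J_k$. On functions of $\bw$ and finitely many $\kappa_k$, a far derivative acts as $\partial_j=-q_jJ(z_j)$. So for a far point $z=z_i$, $i>r$, the operator $M_i$ acts as
\[
L(z)=\alpha J(z)^2+QJ'(z)-\gamma J(z)-\sum_\far q_j\frac{J(z)-J(z_j)}{z-z_j}-\sum_{a=1}^r\frac{J(z)+\partial_{w_a}}{z-w_a}.
\]
Expanding gives $L(z)=\sum_{k\ge-1}z^{-k-2}L_k$, where
\begin{equation}\label{eq:L}
L_k=\sum_{l\ge1}\kappa_lJ_{l+k}+\alpha\sum_{i+l=k}J_iJ_l-Q(k+1)J_k-\sum_{a=1}^r\Big(w_a^{k+1}\partial_{w_a}+\sum_{l=1}^kw_a^{k-l}J_l\Big).
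\end{equation}
The translation $\sum_{j\ge0}\partial_j$ acts as $-L_{-1}$.

We shall expand in the variables $s_2=\kappa_2$, $s_3=\kappa_3-1$ and $s_k=\kappa_k$ ($k\ge4$). The weight of $s_k$ is $\max(k-3,1)$, and $|\nu|$ is the weight of $s^\nu$. If $r\ge1$, we abbreviate $w=w_1$. For $|w|<\min_\far|z_j|$, the operator $M_1$ then acts as
\begin{gather}
M_1=M_1^0-\sum_{k\ge2}s_kw^{k-1}\partial_w-\sum_{k\ge1,\,l\ge0}w^ls_{k+l+2}J_k,\label{eq:M1}\\
M_1^0=\partial_t+\alpha\partial_w^2+(t-w^2)\partial_w+\sum_{b=2}^r\frac{\partial_w-\partial_{w_b}}{w-w_b}.\notag
\end{gather}
By inspection, $M_1$ never lowers the weight, and $L_k$ lowers it by at most $k+2$. In Appendix~\ref{app:comm} we prove
\begin{equation}\label{eq:comm}
[L_k,L_l]=(k-l)L_{k+l},\qquad[L_k,M_1]=2(k+1)w^kM_1-\sum_{i=-1}^{k-2}(2k-i)w^{k-2-i}L_i.
\end{equation}
Let $\cA$ be the algebra of differential operators in $t,\bw$ with coefficients in $\Q[\alpha,t,\bw]$.

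\begin{lemma}\label{lem:alg}
There are $D_\nu\in\cA$ of order at most $|\nu|$, with $D_0=1$ and $D_\nu1=0$ for $\nu\ne0$, such that $\cD=\cD^{(r)}=\sum_\nu s^\nu D_\nu$ has these properties.
\begin{itemize}
\item[(i)] If $f$ lies in an $\cA$-module $\cV$, then $\cD f$ is the only $\Phi\in\cV[[s]]$ with $\Phi|_{s=0}=f$ and $L_k\Phi=0$ for all $k\ge-1$.
\item[(ii)] If $r\ge1$ and $f$ is smooth with $M_1^0f=0$, then $M_1\cD f=0$.
\item[(iii)] Let $r=1$. Each $f_0\in C^\infty(\R)$ starts a unique formal solution $f=\sum_{j\ge0}f_j(t)w^{-j}$ of $M_1^0f=0$. The series $\cD^{(1)}f$ results from $\cD^{(0)}f_0$ by substituting $\kappa_k+w^{-k}$ for $\kappa_k$, for all $k\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Note that $J_1=-\partial_t\in\cA$. Grade $\mathcal N=\cA[J_2,J_3,\dots]$ by $\deg\cA=0$ and $\deg J_k=k$. For $P\in\mathcal N$, obtain $P*L_k\in\mathcal N$ from $PL_k$ by moving all $s_l$ to the left and putting $s=0$. This is a right action of the Lie algebra spanned by the $L_k$, and it commutes with left multiplication by $\cA$. Since $\kappa_3=1+s_3$, formula \eqref{eq:L} gives
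\begin{equation}\label{eq:tri}
P*L_k=PJ_{k+3}+\text{terms of lower degree}.
\end{equation}
Hence the constraints $L_k\Phi=0$ determine all Taylor coefficients of $\Phi$ from the constant one. This proves uniqueness.

By \eqref{eq:tri}, the elements $1*L_{k_1}*\dots*L_{k_i}$ with $i\ge0$ and $k_1\le\dots\le k_i$ form a basis of the left $\cA$-module $\mathcal N$. Let $\varphi(P)\in\cA$ be the coefficient of $1$ in this basis. By \eqref{eq:comm}, any nonempty word in the $L_k$ is a combination of nonempty ordered words. So $\varphi(P*L_k)=0$. Put $D_\nu=\varphi(\partial_s^\nu)/\nu!$. Then $P\cD|_{s=0}=\varphi(P)$ for all $P$, and therefore $L_k\cD=0$.

The $D_\nu$ are computed by the recursion
\begin{equation}\label{eq:rec}
\varphi(PJ_{k+3})=\varphi(PJ_{k+3}-P*L_k).
\end{equation}
If $J_l$ is given the order $\max(l-3,1)$, this recursion never raises the order, so $D_\nu$ has order at most $|\nu|$. Finally $\cD1=1$, because $L_k1=0$.

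(ii) Work with smooth functions on the set where $w\ne w_b$ for $b\ge2$. By \eqref{eq:comm}, $\Psi=M_1\cD f$ satisfies $(L_k-2(k+1)w^k)\Psi=0$. These equations are again triangular as in \eqref{eq:tri}, and $\Psi|_{s=0}=M_1^0f=0$. So $\Psi=0$.

(iii) The coefficient of $w^{-j}$ in $M_1^0f=0$ determines $(j+1)f_{j+1}$ from the earlier terms. Let $\Phi$ be the result of the substitution. Then $\partial_w\Phi=-J(w)\Phi$, and the constraints for $r=0$ turn into
\[
\Big(L_k^{(0)}+\sum_{l\ge1}w^{-l}J_{l+k}\Big)\Phi=0.
\]
This is $L_k^{(1)}\Phi=0$. Multiply the display by $w^{-k-2}$, sum over $k$ and put $s=0$. With $J=J(w)$ we get
\[
\big(\alpha(J^2-J')-(t-w^2)J-J_1\big)\Phi\big|_{s=0}=0,
\]
which says $M_1^0(\Phi|_{s=0})=0$. Hence $\Phi|_{s=0}=f$, and (i) applies.
\end{proof}

The recursion gives $\varphi(J_2)=\sum_a\partial_{w_a}$ and $\varphi(J_4)=\sum_a(t+w_a^2)\partial_{w_a}-(r+2Q)\partial_t$. For $r=0$ it also gives
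\begin{gather*}
\varphi(J_3)=-t\partial_t,\qquad\varphi(J_5)=-t^2\partial_t-\alpha\partial_t^2,\\
\varphi(J_2J_4)=4t\partial_t,\qquad\varphi(J_4^2)=8t^2\partial_t+4(\alpha+Q^2)\partial_t^2.
\end{gather*}
These are the formulas in Theorem~\ref{thm:main}(III).

\subsection{Maximum principle and tail bounds}\label{sec:max}
Let $r\ge1$ in this section, and freeze $\gamma>0$ and $z_0<0$. A \emph{configuration} is a vector $z=(z_1,\dots,z_n)$ with $z_0<w=z_1\le z_j$ for all $j\geq2$. The sets $z_j=w$ ($j\ge2$) are the \emph{walls}. By translation invariance, $\cM G=0$ off the walls, where
\[
\cM=M_1+\frac1{w-z_0}\sum_{j\ge0}\partial_j=\alpha\partial_1^2+\Big(\gamma-\frac{\hat p}{w-z_0}\Big)\partial_1+\sum_{j\ge2}\frac{\partial_j-\partial_1}{z_j-w}+\frac1{w-z_0}\sum_{j\ge1}\partial_j .
\]
Let $\Omega(z^\circ)$ be the set of configurations with $z_j\ge z_j^\circ$ for all $j\ge2$.

\begin{lemma}\label{lem:max}
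Let $O$ be relatively open in $\Omega(z^\circ)$, and suppose that $w$ stays in a compact subset of $(z_0,\infty)$ on $O$. Let $u$ be $C^2$ near $\bar O$ and bounded above on $\bar O$. If $\cM u\ge0$ on $O$ off the walls and $u\le0$ on $\bar O\setminus O$, then $u\le0$ on $O$.
\end{lemma}

\begin{proof}
Let $\phi(x)=x-Ae^{-Bx}$, which is increasing and concave, and let $V=\sum_{j\ge1}\phi(z_j)$. Then
\[
\cM V\le\alpha\phi''(w)+\Big(\gamma+\frac n{w-z_0}\Big)\phi'(w)\le0
\]
on $O$, if first $B$ and then $A$ are chosen large. For $\delta>0$, the function $u_\delta=u+\delta(\frac12\sum_{j\ge2}z_j-V)$ attains its maximum on $\bar O$. Off the walls it satisfies
\begin{equation}\label{eq:strict}
\cM u_\delta\ge\frac\delta2\sum_{j\ge2}\frac1{z_j-w}.
\end{equation}
Suppose that the maximum lies in $O$. There $\partial_ju_\delta\le0$ for $j\ge2$, and $\partial_1u_\delta\ge0$. Off the walls we also have $\partial_1u_\delta=0$ and $\partial_1^2u_\delta\le0$, contradicting \eqref{eq:strict}. On a wall, let $I=\{j\ge2:z_j=w\}$ and approach the point by increasing $z_1$. Multiplying \eqref{eq:strict} by the distance gives $\sum_{j\in I}(\partial_j-\partial_1)u_\delta>0$ in the limit, again a contradiction. So the maximum lies on $\bar O\setminus O$. Let $\delta\to0$.
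\end{proof}

Given a small $\eps$, call a configuration \emph{admissible} if
\[
-z_0\ge1/\eps,\qquad z_j\ge1/\eps\ \ (j>r),\qquad-\eps^{1/2}\le\kappa_2\le0,\qquad1-\eps^{1/2}\le\kappa_3\le1.
\]
Let $z^\circ$ be admissible. On $\Omega(z^\circ)$ we have
\begin{equation}\label{eq:move}
0\le\kappa_k^\circ-\kappa_k\le k\eps^{k-1}(t-t^\circ)\qquad(k\ge1).
\end{equation}
On functions of $t$ and $\bw$,
\begin{equation}\label{eq:cM}
\cM=\rho\,\partial_t+\alpha\partial_w^2+v\,\partial_w+\sum_{b=2}^r\frac{\partial_{w_b}-\partial_w}{w_b-w}+\frac1{w-z_0}\sum_{a=1}^r\partial_{w_a},
\end{equation}
where
\[
\rho=\sum_{j>r}\frac1{z_j^2}\Big(\frac1{z_j-w}+\frac1{w-z_0}\Big),\qquad v=\gamma+\sum_\far\frac{q_j}{w-z_j}=t-\rho w^2+\omega w,\qquad\omega=\frac{\kappa_2z_0}{w-z_0}\ge0.
\]
Let $\rho_0=\kappa_3+\kappa_2/|z_0|\le1$ be the value of $\rho$ at $w=0$. Then $\rho_0\le2\eps\sum_{j>r}z_j^{-2}$, and
\begin{equation}\label{eq:rho}
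\rho\ge\frac{\rho_0}{1+\eps|w|},\qquad\rho\le\frac{\rho_0}{1-\eps|w|}\ \ \text{if }\eps|w|<1,\qquad\frac1{w-z_0}\le\frac{2\eps\rho}{\rho_0}.
\end{equation}
Also, where $\rho_0\ge1/2$, we have $w\le\min_{j>r}z_j\le\sqrt n$. Write $w_-=\max(0,-w_1,\dots,-w_r)$.

\begin{lemma}\label{lem:tails}
Let $K\ge1$ and let $\eps$ be small, depending on $K$. At an admissible configuration with $t,w\ge-\eps^{-1/4}$,
\begin{align}
1-G&\le Ce^{-Kt}&&\text{if }t\ge C_K(1+w_-^2),\label{eq:U}\\
G&\le Ce^{-|t|^{1/2}}&&\text{if }t\le0,\label{eq:L1}\\
G&\le Ce^{-w_-/2}&&\text{if }t\le w_-^2/40.\label{eq:L2}
\end{align}
\end{lemma}

\begin{proof}
Call the configuration $z^\circ$ and work in $\Omega(z^\circ)$.

\emph{Right tail.} Put $\lambda=1/(4\alpha+4r)$ and $B=w_-^\circ+K/\lambda$, and choose $C_K$ so that $t^\circ\ge4B^2$. Let
\[
H=e^{-Kt}+\sum_{a=1}^re^{-\lambda t(w_a+B)}.
\]
For $w\ge-B$ we have $v\ge3t/4-\rho w^2$, since \eqref{eq:move} gives $|\omega w|\le2B(\eps^{1/2}+2\eps t)$ when $w\le0$. Each divided difference in \eqref{eq:cM} contributes at most $\lambda^2t^2e^{-\lambda t(w+B)}$. Hence
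\[
\cM H\le-K\rho e^{-Kt}+\lambda t\,e^{-\lambda t(w+B)}(\rho w^2-t/2).
\]
For $|w|\le B$ the last bracket is nonpositive, as $\rho\le2$. For $w\ge B$ the last term is at most $\rho e^{-Kt}$. So $\cM H\le0$. Now $H\ge1$ at $w=-B$, and $1-G\le np/(\gamma R)$ at $w=R$ by Lemma~\ref{lem:apriori}. Lemma~\ref{lem:max} on $-B<w<R$, with $R\to\infty$, gives $1-G\le H$. At $z^\circ$ we have $H\le(r+1)e^{-Kt}$.

\emph{Left tails.} Put $\Lambda=|t^\circ|^{1/2}$ for \eqref{eq:L1} and $\Lambda=w_-^\circ/2$ for \eqref{eq:L2}. We may assume that $\Lambda$ is large. Let $O$ be given by $t<t^\circ+1$ and, in the second case, $w<-\Lambda$. On $O$ we have $\rho_0=1+o(1)$ and $\kappa_2=o(1)$ as $\eps\to0$, so \eqref{eq:rho} gives
\[
\rho(\Lambda^2+w^2)\ge\Lambda(\Lambda+|w|)/3.
\]
The terms $\omega\max(w,0)$ and $1/(w-z_0)$ are negligible compared with the left side. For $|w|\ge\Lambda$ we have $t\le\rho w^2/3$. For $|w|<\Lambda$, which occurs only in the first case, $t\le1-\Lambda^2$ and $\rho=1+o(1)$. Altogether
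\[
v+\frac1{w-z_0}\le-\frac\rho4(\Lambda^2+w^2).
\]
The function
\[
H=\exp\Big(\Lambda^2(t-t^\circ)+8\Lambda\Big(\arctan\frac w\Lambda-\arctan\frac{w^\circ}\Lambda\Big)-\Lambda\Big)
\]
increases with $w$, so that $\cM H/H\le-\Lambda^2\rho+C\Lambda^2/(\Lambda^2+w^2)\le0$. We have $H\ge1$ at $t=t^\circ+1$, and in the second case also at $w=-\Lambda$. Cut $O$ off at $w=z_0+\delta$, where $G$ is uniformly small by Lemma~\ref{lem:apriori}, and let $\delta\to0$. Lemma~\ref{lem:max} gives $G(z^\circ)\le H(z^\circ)=e^{-\Lambda}$.
\end{proof}

\subsection{The limit laws}\label{sec:limit}
We shall use the interpolation inequality on unit balls,
\begin{equation}\label{eq:LK}
\|f\|_{C^k}\le C_k\|f\|_{C^0}^{1/2}\|f\|_{C^{2k}}^{1/2}.
\end{equation}

\begin{lemma}\label{lem:limit}
For each $r\ge0$ there is a smooth function $F=F_\beta(t;\bw)$ with values in $[0,1]$ and the following properties.
\begin{itemize}
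\item[(a)] Every derivative of $F$ is bounded by a polynomial in $|t|+|\bw|$. If $r\ge1$, then $M_1^0F=0$.
\item[(b)] $F$ satisfies \eqref{eq:U}--\eqref{eq:L2} for every $K$. Its derivatives obey the same bounds up to polynomial factors, with the exponents halved, $C_K$ enlarged and $40$ replaced by $50$.
\item[(c)] For $r=0$, $F$ is the Tracy--Widom law, and for $r=1$ it is the law of \cite{BV1}. Let $f$ be the series of Lemma~\ref{lem:alg}{\rm(iii)} with $f_0=F_\beta$. For $w\ge2+|t|$, the difference $F_\beta(t;w)-\sum_{j\le N}f_j(t)w^{-j}$ and each of its derivatives are $O((1+|t|)^Cw^{-N-1})$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r\ge1$. Take $p=n\to\infty$ and $z_{r+1}=\dots=z_n$. Fix $z_0$ and $\gamma$ so that $\kappa_2=0$, $\kappa_3=1$ and $t=-\eps^{-1/4}$ for one value of $z_n$; here $\eps\asymp n^{-1/3}$. Increase $z_n$, using $t$ as the coordinate. By \eqref{eq:move}, the configurations with $|t|\le\eps^{-1/4}$ are admissible. In this way $G$ becomes a function $u_n(t,\bw)$, symmetric in $\bw$. It is annihilated by \eqref{eq:cM} and by the permuted operators, and the coefficients satisfy $\rho\to1$, $v\to t-w^2$ and $1/(w-z_0)\to0$ in $C^\infty_{\rm loc}$.

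The sum of these $r$ equations has the form treated in Lemma~\ref{lem:reg}. So a subsequence of $u_n$ converges in $C^\infty_{\rm loc}$, and we call the limit $F$. It satisfies $M_1^0F=0$, and Lemma~\ref{lem:reg} applied to $F$ completes (a). Part (b) follows from Lemma~\ref{lem:tails} and \eqref{eq:LK}.

Now let $r=1$. By \cite[Theorem 1.7]{BV1}, the equation $M_1^0F=0$ has only one bounded solution that tends to $1$ as $t,w\to\infty$ and to $0$ as $w\to-\infty$ with $t$ bounded above. It is the spiked limit law, and its limit as $w\to\infty$ is $F_\beta(t)$. By (b), our $F$ is that solution.

Let $dW=\sqrt{2\alpha}\,dB+(t+x-W^2)\,dx$ with a Brownian motion $B$ and $W_0=w$. By It\^o's formula and (b), $F(t;w)=\E F(t+1;W_1)$, where $F$ is read as $0$ after explosion. Changing $t$ to $t+\delta$ is a Cameron--Martin shift of $B$, so
\[
F(t+\delta;w)=\E\big[e^{\delta B_1/\sqrt{2\alpha}-\delta^2/(4\alpha)}F(t+\delta+1;W_1)\big].
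\]
Whatever $w$ is, $W_1\le C(1+|t|+\max_{[0,1]}|B|)$. Indeed, $X=W-\sqrt{2\alpha}B$ satisfies $X'\le-X^2/8$ above a level of that size. By (a) and (b), the $t$-derivatives of $F$ are bounded by polynomials in $|t|$ and $\max(w,0)$. Differentiating in $\delta$ thus bounds each $\partial_t^kF$ by a polynomial in $|t|$, uniformly in $w$.

From now on let $w\ge2+|t|$, and let $O$-constants be polynomial in $|t|$. A polynomially bounded solution of $\alpha y'+(t-w^2)y=-g$ is given by
\[
y(w)=\frac1\alpha\int_w^\infty\exp\Big(-\frac1\alpha\int_w^x(\xi^2-t)\,d\xi\Big)g(x)\,dx.
\]
So $g=O(w^{-j})$ implies $y=O(w^{-j-2})$. The function $y_k=\partial_w\partial_t^kF$ solves this equation with $g=\partial_t^{k+1}F+ky_{k-1}$, and hence $y_k=O(w^{-2})$. Therefore $F_\beta(t)$ is smooth, and it inherits (a) and (b).

Let $U$ be the difference in (c). All $t$-derivatives of $M_1^0U$ are $O(w^{-N})$, and those of $U$ are $O(w^{-1})$. Suppose that the latter are $O(w^{-j})$ with $j\le N$. The argument just given yields $\partial_w\partial_t^kU=O(w^{-j-2})$, and integration from $\infty$ yields $\partial_t^kU=O(w^{-j-1})$. By induction $\partial_t^kU=O(w^{-N-1})$. Since $N$ is arbitrary, the $w$-derivatives follow from (a) and \eqref{eq:LK}.
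\end{proof}

\subsection{Proof of the expansion}\label{sec:proof}
Fix a large $N$ and put $T=\eps^{-\delta}$. Finitely many polynomials in $T$ will occur, depending on $N$ but not on $\delta$. We take $0<\delta\le1/12$ so small that all of them are $O(\eps^{-1/8})$. We claim that, for small $\eps$,
\begin{equation}\label{eq:claim}
\sup_t|R_N(t)|\le\eps^{N/4-2}\qquad\text{if }|\bw|\le T^{1/4}.
\end{equation}

Let $z^\circ$ be the configuration \eqref{eq:z}. If $r=0$, we now declare $z_1$ to be near. This lowers $\kappa_k$ by at most $\eps^k$, so $z^\circ$ is admissible in all cases. For $|t|\ge T-1$, the claim follows from Lemmas~\ref{lem:tails} and \ref{lem:limit}(b) and the monotonicity of $E_\beta$. So let $|t^\circ|\le T$; note that $\gamma>0$, since $\mu/\sigma\ge\eps^{-2}$.

Let $\mathcal O\subset\Omega(z^\circ)$ be given by $t\le2T$, $w\ge-T$ and, if $r\ge1$, $\max_aw_a\le T^3$. By \eqref{eq:move}, all its points are admissible. In particular $|s^\nu|\le\eps^{|\nu|/2}$ on $\mathcal O$.

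\subsubsection*{Step 1: an approximate solution}
Let $\eta=\eps^{N/4-1}$. We construct $\Phi$ with
\begin{equation}\label{eq:res}
|\cM\Phi|\le\eta\rho\quad\text{and}\quad|\Phi|\le2\quad\text{on }\mathcal O.
\end{equation}
For $w\le2\eps^{-1/4}$, put
\[
\Phi_{\rm in}=\sum_{|\nu|\le N}s^\nu D_\nu F_\beta(t;\bw).
\]
Its coefficients and their first derivatives are bounded by polynomials in $T$. For $r\ge1$ this is Lemma~\ref{lem:limit}(a). For $r=0$ we also use Lemmas~\ref{lem:limit}(c) and \ref{lem:alg}(iii), by which their expansions as $w\to\infty$ contain no positive power of $w$.

We have $\cM\Phi_{\rm in}=(M_1-L_{-1}/(w-z_0))\Phi_{\rm in}$. By Lemma~\ref{lem:alg}(ii), $M_1\Phi_{\rm in}$ consists of the terms of $(M_1-M_1^0)\Phi_{\rm in}$ of weight $j>N$. By \eqref{eq:M1}, there are boundedly many of each weight, and they carry at most $j+2$ extra factors $w$. Their sum is therefore $O(\eps^{(N-1)/4-1/8})$. Likewise $L_{-1}\Phi_{\rm in}$ contains only weights $\ge N$. Since $\rho\ge1/2$ here, $\Phi_{\rm in}$ satisfies \eqref{eq:res}. If $r\ge1$, we take $\Phi=\Phi_{\rm in}$.

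Let $r=0$. For $w\ge\eps^{-1/4}$, let $\Phi_{\rm out}$ be $\sum_{|\nu|\le N}s^\nu D^{(0)}_\nu F_\beta(t)$, evaluated with $z_1$ counted as far, that is, at $\kappa_k+w^{-k}$. These shifted variables satisfy $s^\nu=O(\eps^{|\nu|/4})$. Now
\[
\cM\Phi_{\rm out}=\sum_{k\ge-1}w^{-k-2}L_k\Phi_{\rm out}-\frac{L_{-1}\Phi_{\rm out}}{w-z_0}
\]
is a finite sum, and $L_k\Phi_{\rm out}$ contains only weights $\ge N-k-1$. Hence it is $O(\eps^{N/4-1/8}/w)$, and $1/w\le C\rho$ by \eqref{eq:rho}.

Give $1/w$ the weight one. By Lemmas~\ref{lem:alg}(iii) and \ref{lem:limit}(c), the expansions of $\Phi_{\rm in}$ and $\Phi_{\rm out}$ in $s$ and $1/w$ agree through total weight $N$. So for $1\le\eps^{1/4}w\le2$, their difference and its $w$-derivative are $O(\eps^{(N+1)/4-1/8})$. Take a smooth cutoff $\chi(\eps^{1/4}w)$ that falls from $1$ to $0$ on this interval. As $\cM\chi=O(\eps^{-1/4})$, the function $\Phi=\chi\Phi_{\rm in}+(1-\chi)\Phi_{\rm out}$ satisfies \eqref{eq:res}.

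In all cases $\Phi(z^\circ)$ is the sum in \eqref{eq:main} with $m=N$, because $s_2=s_3=0$ for the original far points.

\subsubsection*{Step 2: comparison}
Put $H_1=0$ if $r=0$, and otherwise
\[
H_1=\sum_a\exp\big(w_a-T^3+4T(2T-t)\big).
\]
For $r\ge1$ we have $v\le2T+1$ and $\rho=1+o(1)$ on $\mathcal O$, so \eqref{eq:cM} gives $\cM H_1\le0$. For either sign, let
\[
u=\pm(G-\Phi)-\eta(1+2T-t)-3H_1 .
\]
Then $\cM u\ge0$ and $u\le3$ on $\mathcal O$. By Lemmas~\ref{lem:tails} and \ref{lem:limit}(b), $u\le0$ where $w=-T$, and also where $t\ge T$ and $w\ge0$. If $r\ge1$, then $u\le0$ also where $\max_aw_a=T^3$.

We next show that $u\le\eta$ on the whole slice $t=T$. Consider the part of $\mathcal O$ where $T\le t\le2T$ and $w\le0$. Let $x=w+\sqrt t$ and $g(x)=1/(1+x^2)$. Let $\psi$ be smooth and nondecreasing, with $\psi(y)=y$ for $y\le T^{1/4}$ and $\psi\le2T^{1/4}$. Put
\[
H_2=2T^2g(x)\exp\Big(\alpha(t-2T)+\sum_{b\ge2}\big(2T^{1/4}-\psi(w_b)\big)\Big).
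\]
Here $\rho=1+o(1)$, $v=x(\sqrt t-w)+o(1)$ and $|g'/g|\le1$. A divided difference in \eqref{eq:cM} is nonpositive if $w_b\le T^{1/4}$, and otherwise it is at most $T^{-1/4}H_2$. Since $g''/g\le-2+10x^2/(1+x^2)$,
\[
\frac{\cM H_2}{H_2}\le\alpha-2\alpha+\frac{(10\alpha-2\sqrt T)x^2}{1+x^2}+o(1)<0.
\]
We have $H_2\ge1$ at $t=2T$. At $t=T$ we have $3H_2\le\eta$, because $w_b\ge-T^{1/4}$. Given $z^*\in\mathcal O$ with $t=T$ and $w<0$, apply Lemma~\ref{lem:max} to $u-3H_2$ in $\Omega(z^*)$, on the region just described. It gives $u(z^*)\le\eta$.

Finally apply Lemma~\ref{lem:max} to $u-\eta$ on the part $t\le T$ of $\mathcal O$. We get $u(z^\circ)\le\eta$. As $H_1(z^\circ)\le\eta$, it follows that $|G-\Phi|\le CT\eta$ at $z^\circ$. This proves \eqref{eq:claim}.

\subsubsection*{Step 3: conclusion}
The numbers $q_jz_j^{-3}$ of the far points form a probability vector. So H\"older's inequality gives $|\kappa^\nu|\le\bar\kappa_{|\nu|+3}\le\bar\kappa_{m+4}$ for $|\nu|>m$. By Lemma~\ref{lem:limit}, $|D_\nu F_\beta|\le C(1+|\bw|)^C$ uniformly in $t$. Take $N\ge4m+24$. Since $\eps^{m+4}\le\bar\kappa_{m+4}$, part (I) follows from \eqref{eq:claim} if $\eps$ is small and $|\bw|\le\eps^{-\delta/4}$. In the remaining cases it is trivial after enlarging $C$.

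For (II) we may assume $K\ge1$. Lemmas~\ref{lem:tails} and \ref{lem:limit}(b) give $R_N=O(e^{-4Kt})$. The geometric mean with \eqref{eq:claim} is $R_N=O(\eps^{N/8-1}e^{-2Kt})$. Under the extra condition, Lemma~\ref{lem:apriori} gives $R_N^{(2k)}=O(\eps^{-Ak})$, so that \eqref{eq:LK} yields
\[
R_N^{(k)}=O\big(\eps^{N/16-(Ak+1)/2}e^{-Kt}\big).
\]
Choose $N$ large and estimate the terms with $m<|\nu|\le N$ by Lemma~\ref{lem:limit}(b). This completes the proof of Theorem~\ref{thm:main}. \qed

\part*{Part II. Gaussian and Laguerre Ensembles}

\section{Expansions of the Gaussian ensembles with an external source}

For $a_1\ge\dots\ge a_n$, consider the density proportional to
\begin{equation}\label{eq:G}
{}_0F_0(\lambda/\alpha,a)\,e^{-|\lambda|^2/(2\alpha)}\prod_{i<j}|\lambda_i-\lambda_j|^\beta.
\end{equation}
For $\beta=1,2,4$ it describes a GOE, GUE or GSE matrix plus $\operatorname{diag}(a)$. Define $c_*>a_{r+1}$ by $\sum_{j>r}(c_*-a_j)^{-2}=1$, and put
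\[
\mu=c_*+\sum_{j>r}\frac1{c_*-a_j},\qquad\sigma^3=\sum_{j>r}\frac1{(c_*-a_j)^3},\qquad z_j=\sigma(c_*-a_j).
\]
There is no point $z_0$ now; otherwise use the notation \eqref{eq:kappa}.

\begin{corollary}\label{cor:G}
Theorem~\ref{thm:main} holds for the largest eigenvalue of \eqref{eq:G}, with the same $F_\beta$ and $D_\nu$. The condition in {\rm(II)} reads $n\sigma^2\le\eps^{-A}$.
\end{corollary}

\begin{proof}
In \eqref{eq:pdf}, take $\ell_j^{-1}=1-a_j/\sqrt p$ and $\lambda_i=p+\sqrt p\,x_i$. The factor ${}_0F_0$ becomes a constant times $e^{-\sum\lambda_i/\alpha}\,{}_0F_0(x/\alpha,a)$. As $p\to\infty$, the law of $x$ tends to \eqref{eq:G} by dominated convergence. The Wishart parameters $(\mu-p)/\sqrt p$, $\sigma/\sqrt p$ and $z_1,\dots,z_n$ tend to those above, and $q_0z_0^{-k}\to0$ for $k\ge3$. All bounds are uniform in $p$, so they pass to the limit.
\end{proof}

\section{Expansions in the null case}

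Let $n'=n+Q/2$ and $p'=p+Q/2$. As in \cite{B1}, put
\[
\mu'=(\sqrt{n'}+\sqrt{p'})^2,\quad\sigma'=\sqrt{\mu'}\Big(\frac1{\sqrt{n'}}+\frac1{\sqrt{p'}}\Big)^{1/3},\quad h=\frac14\Big(\frac1{\sqrt{n'}}+\frac1{\sqrt{p'}}\Big)^{4/3},\quad\tau=\frac{4\sqrt{n'p'}}{\mu'}.
\]

\begin{corollary}\label{cor:null}
There are $p_{\beta,jk}\in\Q[\alpha,t,\tau]$ such that, for every $\beta>0$ and $m\ge0$,
\[
E_\beta(I,p;\mu'+\sigma't)=F_\beta(t)+\sum_{j=1}^mh^j\sum_{k=1}^{2j}p_{\beta,jk}(t,\tau)F_\beta^{(k)}(t)+h^{m+1}O(e^{-2t})
\]
as $h\to0$, uniformly in $p/n$ and $t\ge t_0$. The same holds for all $t$-derivatives. For the Gaussian ensemble \eqref{eq:G} with $a=0$, the statement holds with $\mu'=2\sqrt{n'}$, $\sigma'=n'^{-1/6}$, $h=n'^{-2/3}/4$ and $\tau=0$.
\end{corollary}

\begin{proof}
Put $\eta=2\sqrt h$, $u=\sqrt{p'/\mu'}$ and $\bar u=1-u$, so that $\tau=4u\bar u$. Let
\[
A=\sqrt{n/n'}=(1-Q\eta^3u^2/2)^{1/2},\qquad\bar A=\sqrt{\hat p/p'}=(1+Q\eta^3\bar u^2/2)^{1/2},\qquad g=\frac uA+\frac{\bar u}{\bar A}.
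\]
For $\Sigma=I$ and $r=0$, a direct calculation gives
\[
\frac1{z_1}=\frac{\eta u}{Ag^{1/3}},\qquad\frac1{z_0}=-\frac{\eta\bar u}{\bar Ag^{1/3}},\qquad\kappa_k=\frac{z_1^{2-k}-z_0^{2-k}}{z_1^{-1}-z_0^{-1}},\qquad\frac{np\,\sigma^2}{\mu^2}\asymp\eta^{-2}\asymp\eps^{-2}.
\]
Moreover $\mu'+\sigma't=\mu+\sigma\hat t$, where
\[
\hat t=\frac1{A\bar Ag^{4/3}}\Big(t+\frac{1-(u\bar A+\bar uA)^2}{\eta^2u\bar u}\Big).
\]
Now $u\bar A+\bar uA-1$ is divisible by $\eta^3u\bar u$. So $\kappa_k=O(\eta^{k-3})$ and $\hat t-t=O(\eta)$ are power series in $\eta$ with coefficients in $\Q[Q,u,t]$. They are invariant under $(\eta,u)\mapsto(-\eta,\bar u)$, which swaps $z_0$ and $z_1$. Theorem~\ref{thm:main}(II) and Taylor's formula give a differentiable expansion $\sum_j\eta^jP_j(u)F_\beta(t)$, uniform in $u$. The operator $P_j$ has order at most $j$, annihilates constants if $j\ge1$, and satisfies $P_j(\bar u)=(-1)^jP_j(u)$.

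For integer $p$, the law \eqref{eq:pdf} with $\Sigma=I$ is symmetric in $n$ and $p$, and swapping them exchanges $u$ and $\bar u$. Letting $n,p\to\infty$ with any given ratio, we find inductively that $P_j(u)F_\beta=0$ for all odd $j$. For even $j$, the coefficients of $P_j$ are symmetric under $u\leftrightarrow\bar u$, hence polynomial in $\tau$. The Gaussian case is the limit $p\to\infty$, as in Corollary~\ref{cor:G}.
\end{proof}

\subsection{Comments on prior work}
Since $\kappa_4^2=4h(1-\tau)$ and $\kappa_5=h(4-3\tau)$ to leading order, \eqref{eq:first} gives
\[
p_{\beta,11}=\frac{1-2\tau}5\,t^2,\qquad p_{\beta,12}=\frac{\tau-3}{5\beta}.
\]
This agrees with the terms computed in \cite{B1} from the kernel for $\beta=2$, and with those predicted there for $\beta=1$.

The equality of the polynomials for $\beta=1$ and $\beta=4$, conjectured in \cite{B1}, also follows. Treat $\alpha$ and $Q$ as independent in \eqref{eq:rec}. Assign to $\kappa_l$, $\alpha$, $Q$ and $\eta$ the grades $3-l$, $6$, $3$ and $-1$; then $t$ has grade $2$. Each $L_k$ is homogeneous, and $P_{2j}$ has grade $2j$. So $P_{2j}$ is even in $Q$, and it is multiplied by $2^{2j/3}$ under $(\alpha,Q^2,t)\mapsto(4\alpha,4Q^2,2^{2/3}t)$. This map sends $\beta=4$ to $\beta=1$. The normalization of \cite{B1} for $\beta=4$ uses precisely the variables $2^{2/3}t$ and $2^{-2/3}h$.

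\part*{Appendices}
\appendix

\section{The commutation relations}\label{app:comm}

We first check Dub\'edat's identity \cite{Du},
\begin{equation}\label{eq:Du}
[M_i,M_j]=-\frac2{(z_i-z_j)^2}(M_i-M_j).
\end{equation}
It needs $q_i=q_j=1$, but the other points and charges may be arbitrary complex numbers. Take $(i,j)=(1,2)$, put $x=z_1-z_2$, and write $M_i=\alpha\partial_i^2+V_i$. Both $V_1$ and $V_2$ contain $x^{-1}(\partial_1-\partial_2)$. Apart from this term, $V_1$ does not involve $z_2$, and $V_2$ does not involve $z_1$. So the part of the commutator that is linear in $\alpha$ is
\[
\alpha[\partial_1^2-\partial_2^2,x^{-1}](\partial_1-\partial_2)=-2\alpha x^{-2}(\partial_1^2-\partial_2^2).
\]
For the vector fields, partial fractions give
\[
[V_1,V_2]z_k=-\frac2{x(z_k-z_1)(z_k-z_2)}\quad(k\ne1,2),\qquad[V_1,V_2]z_1=-\frac2{x^2}\Big(V_1z_1-\frac1x\Big),
\]
and symmetrically for $z_2$. These are the components of $-2x^{-2}(V_1-V_2)$, which proves \eqref{eq:Du}.

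Apply \eqref{eq:Du} to a polynomial in $\bw$ and finitely many $\kappa_k$. Use first two far points $z,z'$, and then one far point $z$ and the near point $w$. Each operator also differentiates the explicit dependence of the other on its far point. We obtain
\begin{align*}
[L(z),L(z')]&=\frac{L'(z)+L'(z')}{z-z'}-2\,\frac{L(z)-L(z')}{(z-z')^2},\\
[L(z),M_1]&=\frac{L'(z)}{z-w}-2\,\frac{L(z)-M_1}{(z-w)^2}.
\end{align*}
So far these hold at the values $\kappa_k$ of any configuration whose far points exceed the near ones in modulus. Both sides are polynomial in finitely many $\kappa_k$ and affine in the rest. Add $N$ equally spaced points $\zeta$ on a large circle, with charges $c\,\zeta^k/N$. In the limit $N\to\infty$ this adds $c$ to $\kappa_k$ and changes nothing else. Thus the $\kappa_k$ can be varied independently, and the relations hold identically. Expanding in $1/z$ and $1/z'$ gives \eqref{eq:comm}.

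\section{Interior regularity}\label{app:reg}

\begin{lemma}\label{lem:reg}
Let $u(t,\bw)$ be smooth and symmetric in $\bw$, with $|u|\le1$, on the set $|t-t_0|\le1$, $|\bw|\le R+1$. Suppose that
\[
\varrho\,\partial_tu+\alpha\Big(\sum_a\partial_{w_a}^2+\beta\sum_{a<b}\frac{\partial_{w_a}-\partial_{w_b}}{w_a-w_b}\Big)u+\sum_av_a\partial_{w_a}u=0,
\]
with smooth coefficients $v_a$ and $\varrho\ge1/2$. Then each derivative of $u$ at $t=t_0$, $|\bw|\le R$, is bounded by a polynomial in $R$ and finitely many $C^k$-norms of the coefficients.
\end{lemma}

\begin{proof}
We use standard facts on the Dunkl operators \cite{Ro},
\[
T_a=\partial_{w_a}+\frac\beta2\sum_{b\ne a}\frac{1-\pi_{ab}}{w_a-w_b},
\]
where $\pi_{ab}$ swaps two variables. They commute, and they are skew-symmetric in $L^2$ with the weight $\prod_{a<b}|w_a-w_b|^\beta$. On symmetric functions $T_a=\partial_{w_a}$, and the bracket in the equation is $\sum_aT_a^2$. For smooth $f$, the commutator
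\[
[T_a,f]=\partial_{w_a}f+\frac\beta2\sum_{b\ne a}\frac{f-\pi_{ab}f}{w_a-w_b}\,\pi_{ab}
\]
has order zero and smooth coefficients.

Divide the equation by $\varrho$ and apply a monomial $T^\nu$ of degree $k$. Multiply by $\chi^2T^\nu u$, where $\chi(t,|\bw|)$ is a smooth cutoff, and integrate by parts. The commutator terms contain at most $k+1$ operators $T_a$, so they are absorbed by Cauchy--Schwarz after summing over $\nu$. This bounds the weighted space-time $L^2$-norms of order $k+1$ by those of order at most $k$ on a slightly larger cylinder. By induction all these norms are bounded, and the equation bounds those involving $\partial_t$.

Pointwise bounds for the ordinary derivatives now follow as in Sobolev's lemma. One uses the Plancherel and inversion formulas for the Dunkl transform, and the bound $|\partial_{\bw}^\nu E(\bw,i\xi)|\le|\xi|^{k}$ for derivatives of order $k$ of its kernel \cite{Ro}. All constants are polynomial in the stated quantities.
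\end{proof}

\end{document}
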